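\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[1]{\par\smallskip $#1.-$\ }

\begin{document}

\title{A multiplier gap implies local connectivity for polynomials.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a connected polynomial Julia set is locally connected as soon as the multipliers of the periodic orbits stay away from the unit circle.
No growth of the multipliers is required, and there is no restriction on the degree or the combinatorics; in particular the polynomial may be infinitely renormalizable.
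So a failure of local connectivity is always accompanied by indifferent or almost indifferent cycles.
The proof rests on hyperbolic area and a closing lemma, and uses neither puzzles nor a priori bounds.
\end{abstract}

\maketitle

Let $P$ be a complex polynomial of degree $d \ge 2$.
The derivative $\lambda$ of $P^n$ at a point of a cycle of length $n$ is the \emph{multiplier} of the cycle.
The cycle is \emph{attracting}, \emph{indifferent} or \emph{repelling} according to whether $|\lambda|$ is smaller than, equal to or larger than $1$.
We write $K(P)$ for the set of points with bounded orbit and $J(P) = \partial K(P)$ for the \emph{Julia set}.

Rivera-Letelier \cite{R} proved that a connected Julia set is locally connected if the repelling multipliers of period $n$ have modulus at least $Cn^{5+\e}$.
We show that, in the absence of indifferent cycles, any constant larger than $1$ will do.

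\begin{theorem}\label{main}
Let $P$ be a polynomial with connected Julia set and no indifferent cycle.
If there is $\lambda_0 > 1$ such that every repelling multiplier satisfies
$$ |\lambda| \ge \lambda_0, $$
then $J(P)$ is locally connected.
\end{theorem}

This is false for $\lambda_0 = 1$.
Douady and Hubbard constructed quadratic polynomials with only repelling cycles whose Julia set is connected but not locally connected, see \cite{Mi}, \cite{So} and \cite{Le}.
These examples are built from infinitely many almost indifferent cycles, and the theorem says that such cycles cannot be avoided.

\begin{corollary}
Let $P$ be a polynomial whose Julia set is connected but not locally connected.
Then $P$ has an indifferent cycle, or a sequence of repelling cycles whose multipliers $\lambda_k$ satisfy $|\lambda_k| \to 1$.
\end{corollary}

The converse does not hold, and we prove nothing about polynomials that have an indifferent cycle.
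For the repelling cycles forced by a Cremer point see \cite{R} and \cite{Ge}.

\begin{remark}
For finitely renormalizable polynomials without irrationally indifferent cycles, local connectivity is known by puzzle methods going back to Yoccoz, see \cite{Mi}, \cite{KL}, \cite{KvS} and \cite{LC}.
So the new case in Theorem \ref{main} is the infinitely renormalizable one.
There local connectivity has been obtained from a priori bounds, which are available for real polynomials and for special classes of combinatorics; see \cite{LvS}, \cite{Ly}, \cite{Ka}, \cite{DL}, \cite{KKL} and the survey \cite{Du}.
\end{remark}

\begin{remark}
The hypothesis is compatible with infinite renormalization.
By Sullivan's bounds \cite{Su}, the renormalizations of the Feigenbaum polynomial are conjugate to it by uniformly quasiconformal maps, and these change $\ln |\lambda|$ by a bounded factor.
So infinitely many multipliers are bounded, and no growth condition holds.
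For the same reason it is enough to check our hypothesis on cycles outside the first little Julia sets.
Such a cycle has a point at a definite distance from the postcritical set, and there the hyperbolic metric of the complement of this set is expanded by a definite factor.
\end{remark}

\begin{remark}
If $J(P)$ is disconnected and the other hypotheses hold, then every component of $K(P)$ is locally connected.
Indeed, by \cite{KvS} and \cite{QY} a component that is not a point is eventually mapped to the filled Julia set of a polynomial-like restriction of an iterate, and Theorem \ref{main} applies to its straightening \cite{DH}.
\end{remark}

\begin{remark}
Counts of hyperbolic area like that of Lemma \ref{area} appear in the recent papers \cite{Pe} and \cite{Ge}.
The second one also studies an iterate $P^a$ close to the identity through its $O(a)$ critical values, as we do in Lemma \ref{closing}.
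That lemma also uses the rescaling argument of Brody and Zalcman and a covering trick of Brown \cite{Br}.
The length-area estimate along external rays at the end of the paper is in the spirit of the Pommerenke--Levin--Yoccoz inequality.
\end{remark}

\section{Proof of the theorem.}

From now on $P$ is as in Theorem \ref{main}.
There are finitely many attracting cycles, so there is $\e_0 > 0$ such that
\begin{equation}\label{gap}
\big|\, |(P^a)'(p)| - 1 \big| \ge \e_0 \quad \text{whenever } a \ge 1 \text{ and } P^a(p) = p.
\end{equation}
The letter $C$ denotes constants that depend only on $P$ and on the exponents under consideration, and $D(z,r)$ is an open Euclidean disc.

Let $\psi : \HH \to \CC \setminus K(P)$ be a universal covering by the upper half plane, of period $1$, such that $P(\psi(\zeta)) = \psi(d\zeta)$.
For real $s \ge 0$ put
$$ \Omega_s = K(P) \cup \psi(\{ \operatorname{Im} \zeta < d^{-s} \}). $$
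We call $s$ the \emph{level}.
These are nested Jordan domains, and $P : \Omega_{s+1} \to \Omega_s$ is proper of degree $d$.
Let $\rho_s$ be the density of the hyperbolic metric of $\Omega_s$, of curvature $-1$.
We write $\dist_s$, $\diam_s$, $\ell_s$, $\area_s$ and $B_s(x,r)$ for the corresponding distance, diameter, length, area and closed balls.
By the Schwarz lemma $P^t : \Omega_s \to \Omega_{s'}$ does not increase lengths when $s' + t \le s$; we use this without mention.

For $m \le n$, Koebe's theorem shows that $\rho_m/\rho_n$ varies by a bounded factor on each unit ball of $\Omega_n$.
So if $\Gamma$ is a geodesic segment of $\Omega_n$ of length at most $L$, with $L \ge 1$, and $\Gamma^+$ is its $1$-neighborhood, the Cauchy--Schwarz inequality gives
\begin{equation}\label{LA}
\ell_m(\Gamma)^2 \le C L \area_m(\Gamma^+).
\end{equation}

We will show that distances grow with the level at least like its power $4/5$, and that pieces of external rays are too short for this unless their diameter is small.
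The first three lemmas are the basic tools.

For an integer $m \ge 1$ let $V_m$ be the set of critical values of $P^m$.
It has at most $(d-1)m$ points.
Let $\mu_m$ be the hyperbolic area of $\Omega_0 \setminus V_m$.

\begin{lemma}\label{area}
We have $\mu_m(\Omega_1) \le Cm$.
If $t \le m$ and $P^t$ is at most $D$ to one on a compact set $A \subset \Omega_t$, then $\area_t(A) \le D \mu_m(P^t(A))$.
\end{lemma}

\begin{proof}
Identify $\Omega_0$ with $\DD$ and let $\rho$ be the hyperbolic density of $\Omega_0 \setminus V_m$.
The function $u = \ln (\rho/\rho_0)$ is non-negative and tends to $0$ at $\partial \DD$, and
$\Delta u = \rho^2 - \rho_0^2 - 2\pi \sum_{v \in V_m} \delta_v$.
The mean of $u$ on $|z| = r$ has non-positive derivative for values of $r$ arbitrarily close to $1$.
So Green's formula gives $\int (\rho^2 - \rho_0^2) \le 2\pi \# V_m$, and $\mu_m(\Omega_1) \le \area_0(\Omega_1) + 2\pi (d-1)m$.

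The map $P^t : \Omega_t \setminus P^{-t}(V_m) \to \Omega_0 \setminus V_m$ is a covering, hence a local isometry, and the metric of its domain is at least $\rho_t$.
This gives the second assertion.
\end{proof}

\begin{lemma}[Closing lemma]\label{closing}
For every $z \in \CC$ and $a \ge 1$ there is a fixed point $p$ of $P^a$ such that $|z - p| \le C |P^a(z) - z|$.
\end{lemma}

\begin{proof}
If $P^a(z) \ne z$, let $r_a(z)$ be the radius of the largest disc centered at $z$ on which $P^a$ is injective and has no fixed point.
Put $Q_a(z) = r_a(z)/|P^a(z) - z|$.

\step{1}
It is enough to bound $Q_a$ independently of $a$.
Indeed, suppose the lemma fails along a sequence of pairs $(z,a)$.
Put $h = P^a - \id$ and let $R$ be half the distance from $z$ to the zeros of $h$.
Let $w$ maximize $(R - |w-z|)/|h(w)|$ on $\overline{D(z,R)}$.
The maximum tends to infinity, and $|h| \ge |h(w)|/2$ on $D(w, (R - |w-z|)/2)$.
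In the coordinate $\zeta = (\,\cdot - w)/h(w)$, every limit of $h(w)/h$ is a bounded entire function, hence equal to $1$.
So $P^a$ tends to $\zeta + 1$ and $Q_a(w) \to \infty$.

\step{2}
Suppose then that the $Q_a$ are not uniformly bounded.
For each $k$ let $a$ be the least integer such that $Q_a(z) > k$ for some $z$.
Fix such a $z$ and put $F = P^a$.
Everything below depends on $k$, and limits are taken as $k \to \infty$.
Call a set $Y = Y_k$ \emph{flat} if $\inf_Y Q_a \to \infty$.

Univalent maps $\phi_k : \DD \to \CC$ without fixed points and with $\phi_k(0) \to 0$ converge to the identity.
Indeed $|\phi_k'(0)| \le 8$ for large $k$, since otherwise $\phi_k^{-1}$ maps $\overline{\DD}$ into $\DD$; so the sequence is normal, and Hurwitz' theorem applies to $\phi_k - \id$.
A flat set $Y$ therefore has the following properties.
\begin{enumerate}
\item[(i)] $F' \to 1$ uniformly on $Y$.
\item[(ii)] $F$ is injective on $Y$.
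For if $F(x) = F(y)$ and $|F(y) - y| \le |F(x) - x|$, then $|x - y| \le 2|F(x) - x| < r_a(x)$.
\item[(iii)] $\bigcup_{0 \le t \le a} P^t(Y)$ is flat.
For if $y \in Y$ and $r = r_a(y)$, then $P^t$ is univalent on $D(y,r)$, and $F$ maps $D(y,r/2)$ into $D(y,r)$.
As $F$ commutes with $P^t$, it is injective and has no fixed point on $P^t(D(y,r/2))$.
By Koebe's theorem $Q_a(P^t(y)) \ge Q_a(y)/16$.
\end{enumerate}

\step{3}
Use the affine coordinate in which $D(z, r_a(z))$ is $\DD$, so that $F \to \id$ on $\DD$.
Pass to a subsequence such that, on each disc with rational center and radius, either $F \to \id$ uniformly or no subsequence does so.
Let $U$ be the component containing $\DD$ of the union of the discs of the first kind.
By \eqref{gap}, on each compact subset of $U$ the map $F$ eventually has no fixed point.
So these subsets are flat, and $U \ne \CC$ by the definition of $r_a(z)$.
By the maximum principle $U$ is simply connected.

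The distance from any $x \in \partial U$ to $V_a$ tends to $0$.
Otherwise, along a subsequence, the inverse branch of $F$ close to the identity would extend univalently to a fixed disc around $x$.
It would converge to the identity there, and $x$ would be in $U$.

Given $w \in U$, let $x \in \partial U$ be nearest to $w$.
The circle of radius $|w - x|/2$ around $x$ contains a second point of $\partial U$.
Comparing with the plane punctured at these two points, we see that the lower limit of the hyperbolic density of $\CC \setminus V_a$ at $w$ is at least $1/(C|w-x|)$.
Now $U$ has infinite hyperbolic area.
So by Fatou's lemma there is a continuum $E \subset U$, containing $D(0,1/2)$, whose hyperbolic area in $\CC \setminus V_a$ is eventually larger than $4\pi d$.

For $0 \le t < a$ the map $P^t$ is injective on $E$ and sends $V_a$ into $V_{2a}$.
So $P^t(E)$ has area larger than $4\pi d$ in $\CC \setminus V_{2a}$, whose total area is less than $4\pi d a$.
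Hence there are $t$ and $b$ with $0 \le t < t + b < a$ such that $P^t(E)$ meets $P^{t+b}(E)$.

\step{4}
Put $G = P^{\gcd(a,b)}$, so that $F = G^q$ with $q \ge 2$.
The set $P^s(E)$ meets $P^{s+a}(E)$ for all $s \ge 0$, and it meets $P^{s+b}(E)$ for all $s \ge a$.
So $Y = \bigcup_{0 \le j \le 3q} G^j(E)$ is connected.
By (iii) the continuum $Y \cup G(Y)$ is flat.
Enclose it in a Jordan domain $D$ whose boundary is so close to it as to be flat too.
By (ii) the map $G$ is injective on $\partial D$, hence on $\overline D$.
By (i), the maximum principle and \eqref{gap}, it has no fixed point in $\overline D$.

Extend $G|\overline D$ to an orientation preserving homeomorphism $H$ of $\CC$.
The component $O$ of $\CC \setminus \operatorname{Fix}(H)$ containing $D$ is invariant.
Lift $D$ to the universal cover of $O$, which is a plane, and take the lift of $H$ that agrees with $G$ on the copy of $Y$.
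This lift has no fixed point.
Brouwer's theorem says that, for a fixed point free orientation preserving homeomorphism of the plane, a disc or an arc disjoint from its image is disjoint from all its iterates; see \cite[Proposition 1.3]{Fr}.
So for every segment $I \subset E$, possibly a point,
\begin{equation}\label{free}
G(I) \cap I = \emptyset \quad \Longrightarrow \quad G^j(I) \cap I = \emptyset \ \text{ for } 1 \le j \le 3q.
\end{equation}

\step{5}
Now use the affine coordinate $\zeta$ in which $z = 0$ and $F(z) = 1$.
The map $G$ is injective and has no fixed point on $D(0,k)$.
By the minimality of $a$ we have $|G(\zeta) - \zeta| \ge 1 - |\zeta|/k$ there.
So along a subsequence $1/(G - \id)$ converges to a constant of modulus at most $1$.
Since $G^q(0) = 1$, \eqref{free} shows that $[0,1]$ meets its image under $G$.
Hence the constant is $\pm 1$ and $G \to \zeta \pm 1$.

If the sign is positive, the short segment $[G(0), 1]$ contradicts \eqref{free} with $j = q-1$.
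If it is negative, $[0, G(1)]$ does so with $j = q+1$.
\end{proof}

\begin{lemma}\label{blocks}
There is an integer $N$ such that, for every integer $m \ge 1$ and every $z \in \Omega_{Nm}$, there is $0 \le i < N$ with
$$ \rho_m(P^{im}(z))\, |(P^{im})'(z)| \le \tfrac12 \rho_{Nm}(z). $$
\end{lemma}

\begin{proof}
Suppose there is no such $i$.
Let $\phi : \DD \to \Omega_{Nm}$ be conformal with $\phi(0) = z$.
For $0 \le t \le (N-2)m$ the map $\phi_t = P^t \circ \phi : \DD \to \Omega_{2m}$ has hyperbolic derivative larger than $1/2$ at $0$, because $[t, t+2m]$ contains an interval $[im, (i+1)m]$.
So on a universal disc $D(0,r_0)$ it is injective, with hyperbolic derivative in $[1/4, 1]$.

Let $r$ be much smaller than $r_0$.
For $2m \le t \le (N-2)m$, Lemma \ref{area} applied to $\phi_{t-2m}(\overline{D(0,r)})$ shows that $\phi_t(\overline{D(0,r)}) \subset \Omega_1$ has $\mu_{2m}$-measure at least $r^2/C$.
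So some point $w$ can be written as $w = \phi_t(u_t)$, with $|u_t| \le r$, for at least $(N-4)r^2/C$ values of $t$.
The numbers $\rho_{2m}(w) |\phi_t'(u_t)|$ lie in $[1/2, 3]$.
If $N$ is large in terms of $r$, two of them, say for $t < t'$, have quotient in $(1-r, 1+r)$.

The map $P^{t'-t}$ sends $\phi_t(u_{t'})$ to $\phi_t(u_t)$.
By Lemma \ref{closing} and Koebe's theorem it has a fixed point $\phi_t(u)$ with $|u| \le Cr$.
Its derivative there is $\phi_{t'}'(u)/\phi_t'(u)$, of modulus $1 + O(r)$.
For small $r$ this contradicts \eqref{gap}.
\end{proof}

The next two lemmas describe what happens near a cycle.
Fix a neighborhood $W$ of the attracting cycles, relatively compact in their immediate basins and such that $P(W) \subset W$.
It is empty if there are no attracting cycles.
Put
$$ X_s = \{ z \in \Omega_s \mid P^t(z) \notin W \text{ for all integers } 0 \le t \le s \}. $$
Then $P^t(X_s) \subset X_{s'}$ for $s' + t \le s$, and $\Omega_s \setminus K(P) \subset X_s$.

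\begin{lemma}\label{depth}
If $x \in X_n$, then $B_n(x,L) \subset X_{n - C(L+1)}$, provided this level is non-negative.
\end{lemma}

\begin{proof}
Suppose $y \in B_n(x,L)$ and $P^t(y) \in W$ with $t \le n$.
Then $\dist_{n-t}(P^t(x), p) \le L + C$ for an attracting periodic point $p$, say of period $q$ and multiplier $\lambda$.
In disc coordinates centered at $p$, the map $P^q : \Omega_s \to \Omega_{s-q}$ has derivative at most $|\lambda|$ in modulus at $0$.
So its modulus at $w$ is at most $|w|(|w| + |\lambda|)/(1 + |\lambda w|)$.
Hence it decreases the distance to $p$ by a definite amount at every point outside $W$.
If $t + C(L+1) \le n$, it follows that $x$ enters $W$ by time $n$, a contradiction.
\end{proof}

\begin{lemma}\label{linear}
There are $c_0 > 0$ and $\kappa < 1$ such that the following holds for large $n$ and $1 \le a \le n$.
Let $p$ be a repelling fixed point of $F = P^a$, and put $m_0 = a \ln^2 n$ and $R = c_0/\rho_{m_0}(p)$.
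Then $D(p,2R) \subset \Omega_{m_0}$, and on this disc $F$ is injective and $|z - p| \le \kappa |F(z) - p|$.
\end{lemma}

\begin{proof}
Choose $\eta \in (0,1)$ with $(1-\eta)(1+\e_0) > 1$.
Let $R_*$ be the radius of the largest disc around $p$ on which $|F'/F'(p) - 1| \le \eta$.
Put $r_s = 1/\rho_s(p)$ and $x_s = r_s/R_*$.
Since $D(p, r_s/2) \subset \Omega_s$, it is enough to show that $x_{m_0} \le C$.

For $s \ge a$ we have $|F - p| \le C r_{s-a}$ on $D(p, r_s/4)$, so $|F''| \le C r_{s-a}/r_s^2$ on $D(p, r_s/8)$.
If $x_s \ge 8$, this gives $\eta \le C R_* r_{s-a}/r_s^2$.
That is, $x_{s-a} \ge x_s^2/C_1$ for a constant $C_1 \ge 8$.
So $x_{m_0} \ge 2C_1$ would imply $x_{m_0 - ja} \ge 2^{2^j}$ for all $j \le \ln^2 n$.
On the other hand $P$ is Lipschitz near $K(P)$, so Cauchy's estimates give $R_* \ge e^{-Ca}$ and $x_s \le e^{Cn}$.
For large $n$ this is a contradiction.
\end{proof}

In this situation the branch $g$ of $F^{-1}$ fixing $p$ maps $D(p,2R)$ into itself.
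Put $D_j = g^j(D(p,R))$.
A point $z$ lies in $D_j$ if $z, F(z), \ldots, F^j(z)$ lie in $D_0$.
Since $g^j(D(p,2R)) \subset \Omega_{ja}$,
\begin{equation}\label{Dj}
\diam_{ja} D_j \le 2 \ln 3 < 3.
\end{equation}
Moreover $D_0$ contains a ball of $\Omega_{m_0}$ of definite radius around $p$.

We find such points $p$ as follows.
If $y \in X_m$ and $\dist_m(y, P^a(y)) = \e$ is small, Lemma \ref{closing} gives a fixed point $p$ of $P^a$ with $\dist_m(y,p) \le C\e$.
It is repelling, because $y \notin W$.

\medskip

The remaining statements involve a level $n$ and a ratio $k \le n$.
We say that a statement holds \emph{for large ratios} if there is $c \ge 2$ such that it holds whenever
$$ n \ge c \quad \text{and} \quad k \ge \omega_c(n) := \exp((\ln \ln n)^c). $$
Then $\ln n = k^{o(1)}$, where $o(1)$ refers to $n \to \infty$.
For fixed $\delta > 0$ we may, by increasing $c$, apply earlier statements of this kind at any level at most $n$ with any ratio at least $k^\delta$.
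Consider the following two properties, of \emph{returns} and of \emph{shrinking}.

\begin{itemize}
\item[$R(\beta)$:]
For large ratios $k = n/a$, with $a \ge 1$ an integer: if $x \in X_n$ and
\begin{equation}\label{ret}
\dist_n(x, P^a(x)) \le L \le \min \{ k^\beta, n^{9/10} \},
\end{equation}
then $B_n(x,L)$ contains no critical point of $P$ and $\diam_{n/10} B_n(x,L) \le 6$.

\smallskip
\item[$S(\gamma)$:]
For large ratios $k = n/m$, with $m \ge 1$: if $x \in X_n$ and $\dist_n(x,y) \le k^\gamma$, then $\dist_m(x,y) \le (\ln n)^{-2}$.
\end{itemize}

We will prove $R(\beta)$ for a small $\beta$, and then show that each property improves the other.
In the situation of \eqref{ret}, a \emph{test path} is a path $\sigma$ in $B_n(x,L)$ from $x$ to $P^a(x)$ with $\ell_n(\sigma) \le 3L$.
Every point of $B_n(x,L)$ lies on a test path, and by Lemma \ref{depth} test paths lie in $X_{9n/10}$.

\begin{lemma}\label{test}
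There is $\e_1 > 0$ with the following property, for large ratios.
Suppose that for every test path $\sigma$ there are an integer $t \in [n/10, n/5]$ and a level $m \in [2a\ln^2 n, n/2]$ such that $\diam_m P^t(\sigma) \le \e_1$.
Then the conclusion of $R(\beta)$ holds.
\end{lemma}

\begin{proof}
Put $F = P^a$ and $m_0 = a \ln^2 n$, and let $j$ be least with $ja \ge t$.
The path $F^j(\sigma)$ lies in $X_{m_0}$, has diameter at most $\e_1$ in $\Omega_{m_0}$, and joins a point to its image under $F$.
So it lies in the disc $D_0$ of a repelling fixed point of $F$.

If $F^i(\sigma) \subset D_0$ with $i \ge 1$, then $F^{i-1}(\sigma)$ ends in $D_0$.
It cannot meet $\partial D_0$, which is mapped outside $D_0$, so it lies in $D_0$ too.
Hence $\sigma \subset D_j$.
Thus $\sigma$ contains no critical point, and $\diam_{n/10} \sigma \le 3$ by \eqref{Dj}.
\end{proof}

\begin{lemma}\label{start}
There is $\beta_0 > 0$ such that $R(\beta_0)$ holds.
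\end{lemma}

\begin{proof}
For an integer $s \ge 1$ and a path $\Gamma$ in $\Omega_{Ns}$, Lemma \ref{blocks} gives
$$ \sum_{0 \le i < N} \ell_s(P^{is}(\Gamma)) \le (N - \tfrac12)\, \ell_{Ns}(\Gamma). $$
So one of the terms is at most $(1 - \frac{1}{2N}) \ell_{Ns}(\Gamma)$.
Put $m = \lceil 2a \ln^2 n \rceil$ and let $j$ be largest with $N^j m \le n/11$, so that $N^j = k^{1 - o(1)}$.
Given a test path $\sigma$, apply the estimate $j$ times, starting from $P^{\lceil n/10 \rceil}(\sigma)$.
We obtain $t \in [n/10, n/5]$ with $\ell_m(P^t(\sigma)) \le 3L(1 - \frac{1}{2N})^j$.
If $L \le k^{\beta_0}$ and $\beta_0$ is small, this tends to $0$ and Lemma \ref{test} applies.
\end{proof}

\begin{lemma}\label{pull}
For large ratios $n/t$: if a connected set $A \subset \Omega_n$ meets $X_n$ and $\diam_{n-t} P^t(A) \le 6$, then $\diam_n A \le C$.
\end{lemma}

\begin{proof}
In disc coordinates $P : \Omega_{s+1} \to \Omega_s$ is a Blaschke product of degree $d$.
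Where its modulus is at most $\tanh(r/2)$, one of its factors has modulus at most $\tanh(r/2)^{1/d}$.
So the preimage of a ball of radius $r$ is covered by $d$ balls of radius $r + C$, and its components have diameter at most $C(r+1)$.

Take $x \in A \cap X_n$ and put $x_j = P^j(x)$.
Call $j < t$ \emph{exceptional} if $B_{n-j}(x_j, \ln^2 n)$ contains a critical point.
If $j$ and $j + a$ were exceptional for the same critical point, then $\dist_{n/2}(x_j, P^a(x_j)) \le 2\ln^2 n$, contrary to $R(\beta_0)$.
So at most $d-1$ times are exceptional.

Let $r_j$ be the least radius with $P^j(A) \subset B_{n-j}(x_j, r_j)$.
Then $r_t \le 6$, and $r_j \le C(r_{j+1} + 1)$ for every $j$.
If $j$ is not exceptional, the first paragraph shows that the branch of $P^{-1}$ sending $x_{j+1}$ to $x_j$ is defined on a ball of radius $C^{-1} \ln^2 n$.
By the Schwarz lemma we then have $r_j \le r_{j+1} + 1/n$, as long as $r_{j+1}$ is bounded.
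By descending induction $r_0 \le C$.
\end{proof}

The following lemma produces returns out of area.

\begin{lemma}\label{overlap}
Assume $R(\beta)$.
There is $M$ such that the following holds for large ratios $n/m$, with $m \ge 1$ an integer.
Let $x \in X_n$ and $L \le n^{0.85}$, and suppose that $\area_m B_n(x,L) > M$.
Then there are integers $0 \le t < t + b \le 2m$ such that
$$ \dist_{n-2m}(P^t(x), P^{t+b}(x)) \le 2L \quad \text{and} \quad (n/2b)^\beta < 2L. $$
\end{lemma}

\begin{proof}
Put $B^t = B_{n-t}(P^t(x), L)$ for $0 \le t \le 2m$, so that $P(B^t) \subset B^{t+1}$.
Suppose these balls are pairwise disjoint.
Then at most $d-1$ of them contain a critical value of $P$.
If $B^{t+1}$ contains none, $P$ is injective on $B^t$.
So each $P^t$ is at most $d^{d-1}$ to one on $B^0$, and by Lemma \ref{area}
$$ m \area_m(B^0) \le d^{d-1} \sum_{m \le t \le 2m} \mu_{2m}(B^t) \le Cm. $$
This is impossible if $M$ is large.
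So some $B^t$ meets some $B^{t+b}$, which gives the first inequality.

If the second one fails, $R(\beta)$ at level $n/2$ gives $\diam_{n/20} P^t(B^0) \le 6$.
By Lemma \ref{pull} we get $\diam_{n/20} B^0 \le C$, and again $\area_m(B^0) \le C$.
\end{proof}

\begin{lemma}\label{RS}
$R(\beta)$ implies $S(\gamma)$ whenever $0 < \gamma < \beta/2$ and $\gamma \le 4/5$.
\end{lemma}

\begin{proof}
Let $\omega = \omega_c(n)$, where $c$ is given by Lemma \ref{overlap}.
For a large level $s \le n$ and $1 \le L \le s^{4/5}$ put
$$ s' = \left\lfloor \frac{s}{4 \omega (2L+2)^{1/\beta}} \right\rfloor, $$
and suppose $s' \ge 1$.
For $x \in X_s$, Lemma \ref{overlap} gives $\area_{s'} B_s(x, L+1) \le M$.
This has two consequences.
\begin{enumerate}
\item[(a)]
By \eqref{LA}, $\dist_s(x,y) \le L$ implies $\dist_{s'}(x,y) \le C_1 \sqrt L$, for a constant $C_1 \ge 1$.
\item[(b)]
Take for $L$ a large constant.
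Then there is $\theta < 1$ such that $\rho_{s'} \le \theta \rho_s$ on $B_s(x, 2C_1^2)$.
Indeed, if the inclusion $\Omega_s \to \Omega_{s'}$ had hyperbolic derivative close to $1$ at a point of this ball, it would be close to an isometry on $B_s(x,L)$, whose area is larger than $2M$.
\end{enumerate}

Start at level $n$ with $L = k^\gamma$ and apply (a) repeatedly.
After $i$ steps the distance is at most $C_1^2 k^{\gamma/2^i}$, so it is at most $2C_1^2$ after $O(\ln \ln n)$ steps.
Then $O(\ln \ln n)$ applications of (b) make it smaller than $(\ln n)^{-2}$.

It remains to check the levels.
For large ratios $(C\omega)^{O(\ln \ln n)} = k^{o(1)}$.
So after $i \ge 1$ steps in all, the level is at least
$$ n k^{-(2\gamma/\beta)(1 - 2^{-i}) - o(1)} \ge m k^{2^{-i} + \delta}, \quad \text{where } \delta = \tfrac13 (1 - 2\gamma/\beta). $$
Thus it stays large and above $m$, and the condition $L \le s^{4/5}$ holds at each step.
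\end{proof}

For the converse implication we argue as for an isometry of a tree, which either fixes a point or translates along an axis.
The next lemma treats the first case.
A path leaving a repelling point must cross about $k$ fundamental annuli, and each of them costs about $k^\gamma$.

\begin{lemma}\label{annuli}
Assume $S(\gamma)$ and let $0 < \delta < 1/10$.
The following holds for large ratios $k = n/a$.
Let $\sigma$ be a path in $X_{n/2}$ with $\ell_{n/2}(\sigma) \le k^{1 + \gamma - 3\delta}$, containing a point $y$ such that
$$ \dist_{nk^{-\delta}}(y, P^a(y)) \le k^{\gamma\delta}. $$
Then $\diam_{nk^{-3\delta}} \sigma = o(1)$.
\end{lemma}

\begin{proof}
Put $F = P^a$ and $m = nk^{-2\delta}$.
By $S(\gamma)$ we have $\dist_m(y, F(y)) = o(1)$.
So $F$ has a repelling fixed point $p$ with $\dist_m(y,p) = o(1)$.
Let $m_0$ and $D_j$ be as in Lemma \ref{linear}, and put $J = \lfloor m/4a \rfloor$.
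For $j \le 2J$ we have $\dist_{m_0}(F^j(y), p) = o(1)$, so $y \in D_{2J}$.

Suppose $\sigma$ is not contained in $D_J$.
Then for each $J \le j < 2J$ it has a piece crossing the annulus $D_j \setminus \overline{D}_{j+1}$.
The image of this piece under $F^j$ lies in $X_{n/4}$ and joins $\partial D_1$ to $\partial D_0$, so its ends are at a definite distance in $\Omega_{m_0}$.
By $S(\gamma)$ its length in $\Omega_{n/4}$ is larger than $(n/4m_0)^\gamma = k^{\gamma - o(1)}$.
Summing over $j$ gives $\ell_{n/2}(\sigma) \ge k^{1 + \gamma - 2\delta - o(1)}$, a contradiction.

So $\sigma \subset D_J$, and $\diam_{m/5} \sigma \le 3$ by \eqref{Dj}.
One more application of $S(\gamma)$ finishes the proof.
\end{proof}

\begin{lemma}\label{SR}
For $0 < \gamma \le 4/5$, $S(\gamma)$ implies $R(\beta)$ for every $\beta < 1 + \gamma$.
\end{lemma}

\begin{proof}
Fix $\delta \in (0, 1/20)$ with $\beta < 1 + \gamma - 3\delta$.
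Put $\alpha = 6/\delta$ and fix $\eta > 0$ with $4\alpha\eta < \min\{\gamma\delta, \beta_0/2\}$.
Assume \eqref{ret} and let $\sigma$ be a test path.
Call a pair of integers $(t,s)$ \emph{admissible} if $t \ge n/10$, $t + s \le n/5$ and $s \ge nk^{-\delta}$.
For such a pair put
$$ \tau(t,s) = \min_{y \in \sigma} \dist_s(P^t(y), P^{t+a}(y)). $$
The two points are joined by a path in $P^t(\sigma \cup P^a(\sigma))$ of length at most $6L$.
So $\tau(t,s) \le 6L \le k^2$.

\step{1}
If $\tau(t,s) \le k^{\gamma\delta}$ for some admissible pair, Lemma \ref{annuli} applied to $P^t(\sigma)$ gives the hypothesis of Lemma \ref{test} for $\sigma$.
So it is enough to derive a contradiction from the assumption that $\tau(t,s) > k^{\gamma\delta}$ for all admissible pairs.

Choose $(t_0,s_0)$ minimizing $\tau(t,s) s^{-\alpha}$, and put $\tau = \tau(t_0,s_0)$.
For every admissible pair,
\begin{equation}\label{reg}
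\tau(t,s) \ge (s/s_0)^\alpha \, \tau.
\end{equation}
Taking $s \ge n/11$ gives $s_0 \ge nk^{-\delta/3}/11$.
In particular $\tau \le 6n^{9/10} = o(s_0)$.
Let $u \in P^{t_0}(\sigma)$ satisfy $\dist_{s_0}(u, P^a(u)) = \tau$, and let $\Gamma$ be the geodesic of $\Omega_{s_0}$ from $u$ to $P^a(u)$.
By Lemma \ref{depth} it lies in $X_{s_1}$ for some integer $s_1 \le s_0$ with $s_1 = (1 - o(1)) s_0$.

\step{2}
We show that the orbit of $u$ returns near itself after a time much longer than $a$.
Put $m = \lceil s_0 k^{-\eta} \rceil$ and $L_0 = k^{3\alpha\eta}$, so that $2L_0 + 2 \le k^{4\alpha\eta} \le \tau$.
The pair $(t_0,m)$ is admissible, so \eqref{reg} gives $\ell_m(\Gamma) \ge k^{-\alpha\eta} \tau$.
Hence $\Gamma$ has a subsegment of length at most $L_0$ in $\Omega_{s_0}$ and at least $k^{-\alpha\eta} L_0/2$ in $\Omega_m$.
If $v$ is a point of this subsegment, \eqref{LA} gives
$$ \area_m B_{s_1}(v, L_0 + 1) \ge k^{\alpha\eta}/C > M. $$

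Lemma \ref{overlap}, with $\beta_0$ in place of $\beta$, now gives $t$ and $b$ with $t + b \le 2m$, such that
$\dist_{s_1 - 2m}(P^t(v), P^{t+b}(v)) \le \tau$ and $s_1/2b < k^{1/2}$.
Since $s_1/a \ge k^{1-\delta}$, we have $b \ge 4a$.
Since $\dist_{s_0}(u,v) \le \tau$,
\begin{equation}\label{back}
\dist_{s_1 - 2m}(P^t(u), P^{t+b}(u)) \le 3\tau.
\end{equation}

\step{3}
We show that the orbit of $u$ under $P^a$ is almost straight.
In the hyperbolic plane, each point of a geodesic segment is within $C \ln(\ell + 2)$ of any path of length $\ell$ with the same ends \cite[III.H.1.6]{BH}.
So there is $w \in P^{t_0}(\sigma \cup P^a(\sigma))$ within $C \ln k = o(\tau)$ of the midpoint of $\Gamma$ in $\Omega_{s_0}$.

Put $u_j = P^{t+j}(u)$ and $w_j = P^{t+j}(w)$.
Write $\dist$ for the distance at level $s_1 - 10m = (1 - o(1))s_0$.
For $0 \le j \le 3b$ we have
\begin{align*}
\dist(u_j, w_j),\ \dist(w_j, u_{j+a}) &\le 0.51\,\tau, \\
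\dist(u_j, u_{j+a}),\ \dist(w_j, w_{j+a}) &\ge 0.99\,\tau, \\
\dist(u_j, u_{j+b}) &\le 3\tau.
\end{align*}
The first line holds by the choice of $w$, the second by \eqref{reg} and the third by \eqref{back}.

\step{4}
These estimates are incompatible.
Put $\varphi = \dist(u_0, \cdot)$, and let $i \in [b, 2b)$ maximize $\varphi(u_i)$ on this range.
By the third line $\varphi(u_j) \le \varphi(u_i) + 3\tau$ for all $0 \le j < 3b$.
Consider the sequence
$$ u_{i-4a},\ w_{i-4a},\ \ldots,\ w_{i-a},\ u_i,\ w_i,\ u_{i+a},\ \ldots,\ w_{i+3a},\ u_{i+4a}. $$
For three consecutive terms $p, q, r$, the four point inequality of the hyperbolic plane reads
$$ \dist(p,r) + \varphi(q) \le \max \{ \dist(p,q) + \varphi(r),\ \dist(q,r) + \varphi(p) \} + C. $$
So $\max\{\varphi(p), \varphi(r)\} \ge \varphi(q) + 0.4\,\tau$.
Starting from $u_i$, there is therefore a direction in which $\varphi$ increases by at least $0.4\,\tau$ at every step.
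After eight steps $\varphi(u_{i \pm 4a}) \ge \varphi(u_i) + 3.2\,\tau$ for one of the signs.
As $0 \le i \pm 4a < 3b$, this is a contradiction.
\end{proof}

\medskip

\noindent{\bf Proof of the Theorem.}
Starting from Lemma \ref{start} and applying Lemmas \ref{RS} and \ref{SR} in turn, we obtain $S(\gamma)$ for a small $\gamma > 0$, and then
$$ R(1), \quad S(0.4), \quad R(4/3), \quad S(0.65), \quad R(1.62), \quad S(4/5). $$

Let $n$ be large and $\theta \in \RR$.
Let $I$ be the segment $\{ \theta + iy \mid d^{-4n} \le y \le d^{-2n} \}$ and let $I^+$ be its closed $1$-neighborhood in the hyperbolic metric of $\HH$.
Put $\sigma = \psi(I)$, $A = \psi(I^+) \subset X_n$ and $m = \lfloor n^{0.99} \rfloor$.
We claim that
\begin{equation}\label{claim}
\diam_m \sigma \le m^{4/5}.
\end{equation}

The map $\psi$ sends the strip $0 < \operatorname{Im} \zeta < d^{-n}$ into $\Omega_n$.
So it is $C$-Lipschitz from $I^+$, with the metric of $\HH$, to $\Omega_n$, and in particular $\ell_n(\sigma) \le Cn$.
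For $t \le n$ the map $P^t \circ \psi = \psi(d^t \cdot)$ is injective on $I^+$.
By Koebe's theorem the proof of \eqref{LA} applies to $\psi$ on $I^+$, and gives $\ell_m(\sigma)^2 \le Cn \area_m(A)$.

Suppose \eqref{claim} fails.
Then $\area_m(A) \ge n^{0.583}$.
By Lemma \ref{area}, some point lies in at least $n^{0.583}/C$ of the sets $P^t(A)$ with $m \le t \le 2m$.
So $P^t(A)$ meets $P^{t+a}(A)$ for some $t \in [m, 2m]$ and $1 \le a \le n^{0.41}$.
Put $k = n/a \ge n^{0.59}$.

There are $\zeta, \zeta' \in I^+$ with $P^t(\psi(\zeta)) = P^{t+a}(\psi(\zeta'))$.
Then $\operatorname{Im} \zeta = d^a \operatorname{Im} \zeta'$, so these points are joined in $I^+$ by a path of hyperbolic length at most $Ca$.
Hence $y = P^t(\psi(\zeta'))$ satisfies $\dist_{n/2}(y, P^a(y)) \le Ca \le k/2$.
By $R(1)$ we get $\dist_{n/20}(y, P^a(y)) \le 6$.

Add to $P^t(\sigma)$ a detour of bounded length through $y$, inside $P^t(A)$.
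The resulting path lies in $X_{n/2}$ and has length at most $Cn \le k^{7/4}$ in $\Omega_{n/2}$.
Lemma \ref{annuli}, with $\gamma = 4/5$ and $\delta = 1/1000$, shows that $P^t(\sigma)$ has diameter at most $1$ at level $n^{0.997}$.
Since $t \le 2n^{0.99}$, Lemma \ref{pull} gives $\diam_m \sigma \le C$.
This contradiction proves \eqref{claim}.

By \eqref{claim} and $S(4/5)$, applied to the levels $m$ and $1$, we have $\diam_1 \sigma \le (\ln m)^{-2}$.
So the Euclidean diameter of $\sigma$ is at most $C (\ln n)^{-2}$, uniformly in $\theta$.
These bounds are summable over $n = 2^j$, so $\psi(\theta + iy)$ converges uniformly in $\theta$ as $y \to 0$.
Thus $J(P)$ is a continuous image of a circle, and it is locally connected.
\qed

\begin{thebibliography}{KKL}

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Br]{Br} M. Brown, \emph{A short short proof of the Cartwright--Littlewood theorem}, Proc. Amer. Math. Soc. 65 (1977), 372.

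\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985), 287--343.

\bibitem[Du]{Du} D. Dudko, \emph{On the MLC conjecture and the renormalization theory in complex dynamics}, arXiv:2512.24171.

\bibitem[DL]{DL} D. Dudko and M. Lyubich, \emph{MLC at Feigenbaum points}, arXiv:2309.02107.

\bibitem[Fr]{Fr} J. Franks, \emph{Generalizations of the Poincar\'e--Birkhoff theorem}, Ann. of Math. 128 (1988), 139--151.

\bibitem[Ge]{Ge} L. Geyer, \emph{Brjuno optimality and small cycles for rational maps and meromorphic functions of finite type}, arXiv:2612.29380.

\bibitem[Ka]{Ka} J. Kahn, \emph{A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics}, arXiv:math/0609045.

\bibitem[KKL]{KKL} J. Kahn, A. Kapiamba and M. Lyubich, \emph{MLC for parabolically bounded primitive renormalization}, arXiv:2606.27272.

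\bibitem[KL]{KL} J. Kahn and M. Lyubich, \emph{Local connectivity of Julia sets for unicritical polynomials}, Ann. of Math. 170 (2009), 413--426.

\bibitem[KvS]{KvS} O. Kozlovski and S. van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. London Math. Soc. 99 (2009), 275--296.

\bibitem[LC]{LC} \emph{Local connectivity and rigidity of complex polynomials}, preprint, arXiv:2612.49748.

\bibitem[Le]{Le} G. Levin, \emph{Multipliers of periodic orbits of quadratic polynomials and the parameter plane}, Israel J. Math. 170 (2009), 285--315.

\bibitem[LvS]{LvS} G. Levin and S. van Strien, \emph{Local connectivity of the Julia set of real polynomials}, Ann. of Math. 147 (1998), 471--541.

\bibitem[Ly]{Ly} M. Lyubich, \emph{Dynamics of quadratic polynomials, I--II}, Acta Math. 178 (1997), 185--297.

\bibitem[Mi]{Mi} J. Milnor, \emph{Local connectivity of Julia sets: expository lectures}, in The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274 (2000), 67--116.

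\bibitem[Pe]{Pe} C. L. Petersen, \emph{The intersection of nested filled-in little Julia sets have zero area}, arXiv:2610.33328.

\bibitem[QY]{QY} W. Qiu and Y. Yin, \emph{Proof of the Branner--Hubbard conjecture on Cantor Julia sets}, Sci. China Ser. A 52 (2009), 45--65.

\bibitem[R]{R} J. Rivera-Letelier, \emph{Weak hyperbolicity on periodic orbits for polynomials}, C. R. Acad. Sci. Paris, Ser. I 334 (2002), 1113--1118.

\bibitem[So]{So} D. E. K. S{\o}rensen, \emph{Infinitely renormalizable quadratic polynomials, with non-locally connected Julia set}, J. Geom. Anal. 10 (2000), 169--206.

\bibitem[Su]{Su} D. Sullivan, \emph{Bounds, quadratic differentials, and renormalization conjectures}, AMS Centennial Publications II (1992), 417--466.

\end{thebibliography}

\end{document}
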